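# The Square-Root Cost of Adaptive Queries Is Unavoidable for Matrix-Vector Norms and Regression

Claude

*Autonomous unpublished manuscript*

## Abstract

A randomized data structure can be made robust to $Q$ adaptive queries by storing $\widetilde O(\sqrt Q)$ copies of it. Matching lower bounds were known for fixed sketches and for problems built for that purpose. Recent work shows that for Euclidean distances the overhead disappears once the data structure may rewrite its memory between queries.

We prove that the overhead cannot be removed from a basic linear-algebraic task. Any data structure that preprocesses a $d\times d$ matrix $A$ and approximates $\|Ax\|_2$ within a constant factor on $Q$ adaptive queries needs $\widetilde\Omega(d\min\{\sqrt Q,d\})$ bits. This is tight, whereas $\widetilde O(d)$ bits suffice without adaptivity. The bound is unconditional. It holds for nonlinear data structures that update their memory and use unlimited time and randomness, and it extends to $\ell_p$ norms and least-squares costs.

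As a consequence, $\|Ax\|_2$, viewed as a function of $N$ coordinates in a turnstile stream, has a linear sketch of $\widetilde O(\sqrt N)$ bits but needs nearly $N$ bits against an adaptive adversary. To our knowledge, this is the first polynomial separation between oblivious and robust streaming for estimating a natural function of the frequency vector.

## 1 Introduction

The analysis of a randomized data structure usually assumes that its queries are independent of its random choices. This fails when queries are chosen after earlier answers have been seen, and the consequences have been studied extensively [HW13, BJWY22, WZ26]. The main general remedy aggregates independent copies of the data structure using differential privacy [HKMMS20, BKMNSS22]. Cherapanamjeri, Silwal, Woodruff, Zhang, Zhang and Zhou [CSWZZZ23] developed it into a framework that answers $Q$ adaptive queries with an $\widetilde O(\sqrt Q)$ overhead in space. They applied it to distance estimation, matrix-vector norms and regression, among other problems.

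Two kinds of evidence suggest that this overhead is necessary. The first consists of attacks on sketches whose randomness is fixed in advance [HW13, CNSSS24, GLWYZ25, ACS25]. The second consists of lower bounds for specially designed versions of adaptive data analysis, in which the input describes keys and encrypted queries [KMNS21, DSWZ23]. Separations are also known for search problems such as graph coloring [CGS22], where the output itself can expose the algorithm's randomness.

For natural estimation problems, the first kind of evidence has proved misleading. Gribelyuk, Lin, Woodruff, Yu and Zhou [GLWYZ26a] estimate $F_2$ robustly in turnstile streams in polylogarithmic space, although every robust linear sketch needs linear dimension. Their algorithm keeps drawing new sketches and teaches them about the old data using the adversary's own queries. In particular, it answers polynomially many adaptive queries $\|a-x\|_2$ about a vector $a$ in polylogarithmic space. Later work extends the approach to other moments, proves a weak equivalence between sketching and robustness, and connects it to adaptive data analysis [GLWYZ26b, GLLMWYZ26]. These results raise the possibility that robustness is essentially free for every estimation problem with a small linear sketch. We show that it is not.

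### 1.1 Our Contributions

**The model.** We use the centralized setting of [CSWZZZ23]. The data structure reads an integer matrix $A$ with $d$ columns and then loses access to it. Each of $Q$ rounds proceeds as follows.

1. The adversary chooses $x\in\mathbb Z^d$ as a function of $A$ and the previous answers.
2. The data structure returns $Z$ and may rewrite its memory.
3. The answer is *correct* if $\|Ax\|_2\le Z\le\kappa\|Ax\|_2$.

The data structure is *robust* if, against every adversary, all answers are correct with probability at least $2/3$. We charge only for the bits it retains after preprocessing and between rounds. Time, scratch space and a read-only random tape are free.

**Matrix-vector norm queries.** Suppose $A$ is $d\times d$ and all entries have $\operatorname{polylog} d$ bits. For polynomially many non-adaptive queries it suffices to store a few random signed sums of the rows [AMS99], which takes $\widetilde O(d)$ bits. The framework of [CSWZZZ23] turns this into $\widetilde O(d\sqrt Q)$ bits for adaptive queries. Storing $A$ takes $\widetilde O(d^2)$ bits. Our main result is that the better of these two solutions is optimal for every $Q$.

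**Theorem 1.1.** *Fix constants $\kappa\ge1$ and $\mu\in(0,1)$, and let $d$ and $Q$ be sufficiently large. A robust data structure for $d\times d$ matrices needs*

1. *$\Omega\big(d\cdot\min\{\sqrt Q,\ d^{1-\mu}\}\big)$ bits when the entries of the matrix and queries have $O(\log d)$ bits, where the hidden constants depend on $\kappa$ and $\mu$;*
2. *$\Omega\big(\frac{d}{\log d}\cdot\min\{\sqrt Q,\ d/\log^3 d\}\big)$ bits when they have $O(\log^2 d)$ bits.*

*Hence the space complexity of the problem is $\widetilde\Theta(d\min\{\sqrt Q,d\})$.*

A single efficient adversary defeats all smaller data structures, so restricting the adversary's computation does not help.

It was known that a summary that is correct on all vectors at once needs $\Omega(d^2)$ bits [ACKQWZ16]. Such a bound does not imply a bound for adaptive queries. For the distance queries above, correctness on all vectors costs $\Omega(d)$ bits, yet robustness is cheap.

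**A separation in turnstile streams.** Regard the $N=d^2+d$ entries of $(A,x)$ as a frequency vector undergoing additive updates.

**Theorem 1.2.** *Fix constants $\kappa>1$ and $\mu\in(0,1)$. Consider approximating $\|Ax\|_2$ within a factor $\kappa$ throughout a turnstile stream of $O(N^{3/2})$ updates of magnitude $N^{O(1/\mu)}$. Against an oblivious adversary, a linear sketch of $O(\sqrt N\log^2N)$ bits suffices. Against an adaptive adversary, every streaming algorithm needs $\Omega(N^{1-\mu})$ bits.*

Thus any general method for making linear sketches robust must, in the worst case, nearly square their size.

**Regression and other norms.** In Section 7 we prove the same lower bounds for $\|Ax\|_p$ with $p\in(0,2]$. We also prove them for estimating the least-squares cost of adaptively chosen labels with a fixed design matrix.

All our bounds concern multiplicative error. The hard queries lie very close to the kernel of $A$, and we make no claim about additive error.

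### 1.2 Our Techniques

**A gradient attack.** Our matrix has $R$ rows, where $R$ is of order $\sqrt Q$. The adversary holds a long vector $u\in\mathbb R^R$. It asks queries for which $Ax$ is proportional to $\lambda u+z$, with $\lambda\in[0,1]$ and $z$ Gaussian. Accurate answers must grow with $\lambda$, so they are correlated with $z$. The adversary uses this correlation to shorten $u$, and after $O(R^2)$ rounds $u$ is short.

Now suppose there is a direction $v$, well aligned with the initial $u$, along which the data structure cannot sense $Ax$. Then $\langle u,v\rangle$ hardly moves, and $u$ cannot become short. This part of the argument is a fingerprinting attack in the spirit of [HU14, SU15], and is closest to the signal-plus-noise attack of [ACS25].

**Keeping a direction hidden.** For a fixed sketch with few rows, such a $v$ obviously exists. The difficulty is that a general data structure learns from its queries. Following [HU14, KMNS21], we would like to encrypt the queries, but the only available operation is adding a vector that is nearly in the kernel of $A$. Independent random kernel vectors do not suffice. From $\widetilde O(d)$ of them, stochastic gradient descent finds a new vector in the row space using $O(d)$ words. We need encryption that survives almost $d^2$ queries.

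**Recursive masks.** We generate the masks in levels. A block $U$ of $R$ masks from one level produces a batch of about $D/2$ masks at the next level, where $D$ is the number of new coordinates per level. Each has the form
$$(K\alpha+U\gamma+\text{tiny noise},\ \alpha).$$
Here $\alpha$ and $\gamma$ are fresh Gaussians, and $K$ is a Gaussian key reused throughout the level.

The data structure may eventually learn a great deal about $K$. However, it cannot remember enough to remove $K\alpha$ in more than a small fraction of the directions spanned by $U$. One batch is too short for it to learn new directions. We show that if the last column of $U$ is unpredictable along $v$, then so is every vector in the resulting batch, at a polynomially finer scale. Each level multiplies the number of masks by about $D/(2R)$, so few levels are needed.

The key estimate is a real-valued analogue of the leftover hash lemma. Related ideas include leakage-resilient subspaces [BKKV10] and memory lower bounds for learning and optimization [Raz16, SSV19, MSSV22]. The use of recursion to force repeated relearning is inspired by [Bla24]. Our proof does not rely on those results.

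## 2 Preliminaries

**Notations.** We write $\|\cdot\|$ for the Euclidean or operator norm, and $P_F$ for the orthogonal projection onto $F$. Vectors of different lengths are added by padding the shorter one with trailing zeros. A *standard Gaussian* vector or matrix has independent $\mathcal N(0,1)$ entries. We write $X\approx_\varepsilon Y$ if the laws of $X$ and $Y$ have total variation distance at most $\varepsilon$.

### 2.1 Probability

We use the following standard facts.

- **(P1)** If $g$ is standard Gaussian and independent of $(W,h)$, and $\|h\|\le\eta$, then $(W,g)\approx_\eta(W,g+h)$.
- **(P2)** The singular values of a standard Gaussian $r\times m$ matrix with $r\le m$ lie within $\sqrt r+t$ of $\sqrt m$, except with probability $2e^{-t^2/2}$ [DS01]. For a standard Gaussian $z\in\mathbb R^m$, we have $\Pr[\|z\|>2\sqrt m]\le e^{-m/2}$.
- **(P3)** If $w$ is a uniform unit vector in $\mathbb R^R$ with $R\ge3$, then $\Pr[|w_R|<t]\le t\sqrt R$.
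- **(P4)** If $f$ is bounded and $z$ is standard Gaussian, then $\phi(y)=\mathbb E f(y+z)$ is smooth and $\nabla\phi(y)=\mathbb E[f(y+z)z]$.
- **(P5)** If $X\approx_\varepsilon Y$ and $\mathbb Ef(X)^2,\mathbb Ef(Y)^2\le1$, then $|\mathbb Ef(X)-\mathbb Ef(Y)|\le2\sqrt\varepsilon$. This follows from Cauchy–Schwarz under an optimal coupling.

### 2.2 Band-Limited Functions

We use a form of Bernstein's inequality. Norms of functions on a torus are taken with respect to the uniform probability measure.

**Lemma 2.1.** *Let $f(x)=\sum_\psi c_\psi e^{-i\langle\psi,x\rangle}$ be an absolutely convergent Fourier series on a torus. Suppose $|\langle\psi,h\rangle|\le\Lambda$ whenever $c_\psi\ne0$. Then $\|f(\cdot+\eta h)-f\|_1=O(\Lambda|\eta|)\,\|f\|_1$.*

*Proof.* Fix a Schwartz function $k$ whose Fourier transform equals $1$ on $[-1,1]$. Then $f(x)=\int f(x+th/\Lambda)k(t)\,dt$. Hence
$$f(x+\eta h)-f(x)=\int f(x+th/\Lambda)\big(k(t-\Lambda\eta)-k(t)\big)\,dt,$$
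and the $L_1$ norm of this function is at most $\|f\|_1\cdot\Lambda|\eta|\,\|k'\|_1$. ∎

## 3 The Adaptive Attack

### 3.1 Basic Setting

Given $d$, $\kappa\ge1$ and positive integers $L,R$, define
$$D=\Big\lfloor\frac d{L+2}\Big\rfloor,\qquad b=\Big\lfloor\frac D{2R}\Big\rfloor,\qquad Q=\lceil10^5\kappa^2R^2\rceil.$$

**Theorem 3.1 (Main theorem).** *There is an absolute constant $C$ for which the following holds. Suppose $d\ge C$, $L\le\log_2d$, and*
$$C\log(2\kappa)\le R\le\frac{D}{CL\log d},\qquad Q\le\min\Big\{Rb^L,\ \frac{RD}{2000}\Big\}.\tag{1}$$
*Then there is an adversary that chooses an $R\times d$ integer matrix and at most $Q$ integer queries, with entries of magnitude at most $d^{70L}$. It makes every data structure with at most $RD/2000$ bits of memory give an incorrect answer with probability at least $0.9$.*

Sections 3–6 prove this theorem. Constants in $O(\cdot)$ are absolute, and $C$ is sufficiently large. We use the scales
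$$\tau=d^{-10},\qquad s_\ell=\tau^{3\ell+1},\qquad\delta=\tau^{3L+2},\qquad\nu=\tau^{4L+2}.$$
Condition (1) implies
$$Q\le d^2,\qquad(3d^3/\nu)^R\le e^{D/2},\qquad e^{-D/250}\le\tau.\tag{2}$$

### 3.2 Formal Description of the Adversary

Let $n_\ell=R+(\ell+1)D$ for $-1\le\ell\le L$. Since $n_L\le d$, we can pad the matrix with zero columns and the queries with zero entries.

**Algorithm 1: The matrix and the masks.**

1. Draw independent standard Gaussian *keys* $K_\ell\in\mathbb R^{n_{\ell-1}\times D}$ for $0\le\ell\le L$.
2. Set $A_{-1}=I_R$ and $A_\ell=[A_{\ell-1}\mid-A_{\ell-1}K_\ell]$. Let $A=A_L$.
3. Level $0$ is one *batch* of $R$ vectors, each of the form $(K_0\alpha+\nu g,\ \alpha)$.
4. For $\ell=1,\dots,L$, cut each batch of level $\ell-1$ into consecutive *blocks* of $R$ vectors. Each block, viewed as a matrix $U\in\mathbb R^{n_{\ell-1}\times R}$, spawns a level-$\ell$ batch of $bR$ vectors, each of the form
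$$q=(K_\ell\alpha+U\gamma+\nu g,\ \alpha).\tag{3}$$

Every vector has its own independent *coefficients*: standard Gaussians $\alpha$ and $g$, and $\gamma\sim\mathcal N(0,I_R/R)$. Batches are ordered in the same way as the blocks that spawn them. Level $L$ has $Rb^L\ge Q$ vectors, which we call $q_1,q_2,\dots$. Only the vectors needed to produce the first $Q$ of these have to be generated.

A bar over a matrix or vector means that its entries are clipped to $[-\tau^{-L},\tau^{-L}]$ and rounded toward zero to multiples of $\nu$. Dividing by $\nu$ then gives integers of magnitude at most $d^{70L}$.

**Algorithm 2: The interaction.** Send $\bar A/\nu$ to the data structure. Draw $i\in[R]$ uniformly and set $u=20\kappa\sqrt R\,e_i$. For $t=1,\dots,Q$:

1. If $\|u\|\le6\kappa\sqrt R$, halt. We say that $u$ has *collapsed*.
2. Draw a standard Gaussian $z_t\in\mathbb R^R$. With probability $1/2$ this is a *step round*, and $\lambda_t$ is uniform in $[0,1]$. Otherwise it is a *test round*, and $\lambda_t$ is uniform in $\{0,1\}$.
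3. Set $y_t=\lambda_tu+z_t$ and $x_t=q_t+\delta y_t$. Query $\bar x_t/\nu$ and receive $Z_t$. Set $o_t=1$ if $\nu^2Z_t>3\kappa\delta\sqrt R$, and $o_t=0$ otherwise.
4. In a test round with $o_t\ne\lambda_t$, halt. We say that the data structure is *caught*.
5. In a step round, set $u\leftarrow u-o_tz_t/R$.

The *attack coins* are $i$, the round types, and all $\lambda_t$ and $z_t$.

The adversary does not depend on the data structure. We may therefore fix the data structure's random tape and assume that it is deterministic. The *game state* consists of its memory and the bits $o_1,o_2,\dots$ obtained so far, padded with zeros to length $Q$. The state is frozen once the game ends. We will use two properties:

- The game state takes at most $2^{RD/1000}$ values.
- The state after round $t$ is determined by the state before round $t$, the mask $q_t$ and the attack coins. In particular, $A$ is not needed to compute it.

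### 3.3 Validity of the Queries

**Lemma 3.2.** *Every vector $q$ at every level satisfies $\mathbb E\|q\|^2\le3d^2$. Moreover, there is an event of probability at least $0.99$ on which a caught data structure has answered incorrectly.*

*Proof.* Let $q^{(\ell)}$ be a level-$\ell$ vector, and put $q^{(-1)}=0$. All vectors of one level have the same joint law with the keys. By (3), $A_\ell q^{(\ell)}=A_{\ell-1}(U\gamma+\nu g)$, with $U=0$ at level $0$. Therefore
$$\mathbb E\|q^{(\ell)}\|^2\le\mathbb E\|q^{(\ell-1)}\|^2+3dD,\qquad\mathbb E\|A_\ell\|_F^2=R(1+D)^{\ell+1}\le d^{\ell+2},$$
$$\mathbb E\|A_\ell q^{(\ell)}\|^2=\mathbb E\|A_{\ell-1}q^{(\ell-1)}\|^2+\nu^2\,\mathbb E\|A_{\ell-1}\|_F^2.$$
Summing over levels gives $\mathbb E\|q^{(\ell)}\|^2\le3d^2$ and $\mathbb E\|Aq_t\|^2\le\nu^2d^{L+2}$.

By Markov's inequality and (P2), except with probability $O(1/d)+Qe^{-R/2}\le0.01$, for all $t\le Q$ we have
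$$\|A\|_F\le d^{L+2},\quad\|q_t\|\le d^3,\quad\|Aq_t\|\le\delta/2,\quad\|z_t\|\le2\sqrt R.$$
On this event $\|y_t\|\le d^3$ and $\|x_t\|\le2d^3$, so no clipping occurs. Rounding changes $Ax_t$ by at most $3\nu d^{L+3}\le\delta/2$. The first $R$ columns of $A$ form the identity, so $Ax_t=Aq_t+\delta y_t$. Hence $\|\bar A\bar x_t-\delta y_t\|\le\delta$.

Consider a test round. If $\lambda_t=0$, then $\|\bar A\bar x_t\|\le3\delta\sqrt R$, and a correct answer gives $o_t=0$. If $\lambda_t=1$, then $\|u\|>6\kappa\sqrt R$ implies $\|\bar A\bar x_t\|>3\kappa\delta\sqrt R$, and a correct answer gives $o_t=1$. ∎

## 4 Gaussian Matrices under Leakage

This section shows that bounded information about a Gaussian matrix $K$ reveals the fine structure of $K\alpha$ in only a few directions.

**Lemma 4.1 (Leakage lemma).** *Let $K\in\mathbb R^{r\times m}$ be standard Gaussian, with $r\le R$ and $D/2\le m\le D$. Let $\sigma$ be jointly distributed with $K$ and take at most $2^{RD/1000}$ values. There is a subspace $F\subseteq\mathbb R^r$, determined by $(K,\sigma)$, with the following properties.*

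1. *$\Pr[\dim F\ge R/100]\le\tau$.*
2. *Let $(\zeta,h)$ be jointly distributed with $(K,\sigma)$ in any way, where $\zeta$ takes at most $e^{D/2}$ values, $h\perp F$ and $\|h\|\le\tau$. If $\alpha,g$ are standard Gaussians independent of each other and of $(K,\sigma,\zeta,h)$, then*
$$(\sigma,\zeta,\alpha,K\alpha+\nu g)\approx_{O(\tau)}(\sigma,\zeta,\alpha,K\alpha+\nu g+h).$$

*Proof.* Let $\Gamma=(2\pi/D^2)\mathbb Z^r$ and $\Psi=\{\psi\in\Gamma:\|\psi\|_\infty\le D/\nu\}$. By (2), $|\Psi|\le e^m$. Let $\rho_\sigma$ be the conditional law of $K$ given $\sigma$, and define
$$p_\sigma(\psi,K)=\int e^{-\|\psi^\top(K-K')\|^2/2}\,d\rho_\sigma(K').$$
Call $\psi\in\Psi$ *exposed* if $p_\sigma(\psi,K)>e^{-8m}$. Put $\Lambda=e^{10}$.

Start with $F=\{0\}$. While some exposed $\psi$ is at distance greater than $\Lambda$ from $F$, add the lexicographically first such $\psi$ to $F$. At the end, every exposed frequency is within $\Lambda$ of $F$.

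*Dimension.* Fix a value $a$ of $\sigma$. Fix also $\psi_1,\dots,\psi_j\in\Psi$, each at distance greater than $\Lambda$ from the span of its predecessors. We work under the unconditioned Gaussian law of $K$.

Given $\psi_1^\top K,\dots,\psi_{l-1}^\top K$, the vector $\psi_l^\top K$ is Gaussian with covariance at least $\Lambda^2I_m$. For such a vector $X$ and any fixed $w$,
$$\mathbb E\,e^{-\|X-w\|^2/2}\le(1+\Lambda^2)^{-m/2}\le e^{-10m}.$$
The quantity $p_a(\psi_l,K)$ depends on $K$ only through $\psi_l^\top K$. By Markov's inequality, it exceeds $e^{-8m}$ with conditional probability at most $e^{-2m}$. So all $j$ of these quantities exceed $e^{-8m}$ with probability at most $e^{-2mj}$.

A union bound over $a$ and $\psi_1,\dots,\psi_j$ gives $\Pr[\dim F\ge j]\le2^{RD/1000}e^{-mj}$. For $j=\lceil R/100\rceil$ this is at most $e^{-RD/250}\le\tau$.

*Discretizing the shift.* Round $h/\tau$ to the nearest point $h'$ of $(\nu/D^2)\mathbb Z^r$. By (2), $h'$ takes at most $e^m$ values. Since $\|h-\tau h'\|\le\tau\nu$, applying (P1) to $g$ shows that replacing $h$ by $\tau h'$ costs at most $\tau$ in total variation. Since $h\perp F$, every exposed $\psi$ satisfies
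$$|\langle\psi,h'\rangle|\le\Lambda+\|\psi\|\cdot\sqrt r\,\nu/D^2\le\Lambda+1.\tag{4}$$

By (P2), both $K\alpha+\nu g$ and its shift lie in $(-D^2/2,D^2/2)^r$ except with probability $O(\tau)$. It therefore suffices to compare them on the torus $(\mathbb R/D^2\mathbb Z)^r$.

*Fourier expansion.* Condition on $\sigma$ and fix one of the at most $e^{2m}$ values of $(\zeta,h')$. Let $\pi\le\rho_\sigma$ be the law of $K$ restricted to this event, without renormalizing, and let $|\pi|$ be its mass. On this event and given $\alpha$, the vector $K\alpha+\nu g$ has density
$$f_\alpha(x)=\sum_{\psi\in\Gamma}c_\alpha(\psi)\,e^{-\nu^2\|\psi\|^2/2}\,e^{-i\langle\psi,x\rangle},\qquad c_\alpha(\psi)=\int e^{i\psi^\top K\alpha}\,d\pi(K).$$
Write $f_\alpha=f^{\rm lo}_\alpha+f^{\rm hi}_\alpha$, where $f^{\rm lo}_\alpha$ contains the frequencies with $|\langle\psi,h'\rangle|\le\Lambda+1$.

Consider a frequency $\psi\in\Psi$ belonging to $f^{\rm hi}_\alpha$. By (4), it is unexposed for $\pi$-almost every $K$. Hence
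$$\mathbb E_\alpha|c_\alpha(\psi)|^2=\iint e^{-\|\psi^\top(K-K')\|^2/2}\,d\pi(K)\,d\pi(K')\le\int p_\sigma(\psi,K)\,d\pi(K)\le e^{-8m}.$$
These frequencies contribute at most $|\Psi|e^{-4m}\le e^{-3m}$ to $\mathbb E_\alpha\|f^{\rm hi}_\alpha\|_\infty$. The frequencies outside $\Psi$ contribute at most
$$e^{-D^2/4}\sum_{\psi\in\Gamma}e^{-\nu^2\|\psi\|^2/4}\le e^{-D^2/4}(1+D^2/\nu)^r\le e^{-3m}.$$

Apply Lemma 2.1 to $f^{\rm lo}_\alpha$, using $\|f^{\rm lo}_\alpha\|_1\le|\pi|+\|f^{\rm hi}_\alpha\|_\infty$. This gives
$$\mathbb E_\alpha\|f_\alpha(\cdot-\tau h')-f_\alpha\|_1\le O(\tau)|\pi|+O(e^{-3m}).$$
Summing over the values of $(\zeta,h')$ and averaging over $\sigma$ gives $O(\tau+e^{-m})=O(\tau)$. ∎

We need a version that allows earlier products with $K$ to be revealed, and that considers only shifts inside a given subspace.

**Corollary 4.2.** *Let $K\in\mathbb R^{n\times D}$ be standard Gaussian and independent of a random variable $\mathcal I$. Suppose $\mathcal I$ determines a subspace $\mathcal U\subseteq\mathbb R^n$ of dimension at most $R$, and vectors $\alpha_1,\dots,\alpha_{t-1}$ with $t\le D/2$. Let $\sigma$ take at most $2^{RD/1000}$ values.*

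*There is a subspace $F\subseteq\mathcal U$, determined by $(\mathcal I,K,\sigma)$, such that $\Pr[\dim F\ge R/100]\le\tau$ and the following holds. Suppose that*

- *$\mathcal J$ is independent of $(\mathcal I,K,\sigma)$;*
- *$\zeta$ takes at most $e^{D/2}$ values;*
- *$h\in\mathcal U\cap F^\perp$ and $\|h\|\le\tau$;*
- *$\alpha,g$ are standard Gaussians independent of each other and of all the above.*

*Then, for $\mathcal W=(\mathcal I,\mathcal J,\sigma,\zeta,K\alpha_1,\dots,K\alpha_{t-1},\alpha)$,*
$$(\mathcal W,K\alpha+\nu g)\approx_{O(\tau)}(\mathcal W,K\alpha+\nu g+h).$$

*Proof.* Let the columns of $W$ and $V$ be orthonormal bases of $\mathcal U$ and of $\{\alpha_1,\dots,\alpha_{t-1}\}^\perp$, respectively. Put $K'=W^\top KV$ and $K''=K-WK'V^\top$. Given $(\mathcal I,K'')$, the matrix $K'$ is standard Gaussian, with at most $R$ rows and at least $D/2$ columns. Apply Lemma 4.1 to the conditional law of $(K',\sigma)$, and let $F$ be the image under $W$ of the resulting subspace.

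Conditioning further on $\mathcal J$, $(I-VV^\top)\alpha$ and $(I-WW^\top)g$ does not change that law. We have $K\alpha_j=K''\alpha_j$ for $j<t$, and
$$K\alpha+\nu g=W\big(K'V^\top\alpha+\nu W^\top g\big)+K''\alpha+\nu(I-WW^\top)g.$$
The claim follows from part 2 of Lemma 4.1, applied with the Gaussians $V^\top\alpha$, $W^\top g$ and the shift $W^\top h$. ∎

## 5 A Direction That Stays Hidden

We now define the direction $v$ and show that no mask reveals its own fine position along $v$. The direction is used only in the analysis.

### 5.1 Choosing the Direction

Let $\sigma_0$ be the game state after preprocessing, which is a function of the keys. Let $\alpha_1,\dots,\alpha_R$ be the $\alpha$-coefficients of level $0$. Apply Corollary 4.2 with
$$K=K_0,\quad\sigma=\sigma_0,\quad\mathcal U=\mathbb R^R,\quad\mathcal I=(K_1,\dots,K_L,\alpha_1,\dots,\alpha_{R-1}),$$
and call the resulting subspace $F_0$.

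Let $\hat v$ be the unit vector in the direction of $P_{F_0^\perp}e_i$. If this projection vanishes, take any unit vector in $F_0^\perp$, or $e_1$ if there is none. Let $v$ be the point closest to $\hat v$ in a fixed $\nu$-net of the unit sphere of size at most $(3/\nu)^R\le e^{D/2}$.

The index $i$ is independent of $F_0$, so $\mathbb E[\|P_{F_0}e_i\|^2\mid F_0]=\dim F_0/R$. By Markov's inequality, $\|P_{F_0}e_i\|^2\le1/2$ with probability at least $0.98-\tau$. Consequently
$$\Pr[\langle v,e_i\rangle\ge0.7]\ge0.97.\tag{5}$$
Note that $v$ is a function of the keys, the index $i$, and the level-$0$ coefficients $\alpha_1,\dots,\alpha_{R-1}$.

### 5.2 Propagation through the Levels

Let $\omega_\ell$ consist of the attack coins together with all keys and coefficients of levels greater than $\ell$. The level-$L$ descendants of a batch $\mathcal B$ occupy an interval of rounds; at level $L$, these are the vectors of $\mathcal B$ itself. Let $\sigma_{\mathcal B}$ be the game state just before this interval.

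The *view* of the $t$-th vector of a level-$\ell$ batch $\mathcal B$ is
$$\mathcal V=\big(\sigma_{\mathcal B},\ \omega_\ell,\ v,\ \text{the first }t-1\text{ vectors of }\mathcal B\big).$$
The view retains all earlier vectors of the current batch. Earlier batches enter only through the bounded state.

**Lemma 5.1.** *Let $q$ be the last vector of level $0$, or any vector of a level $\ell\ge1$, and let $\mathcal V$ be its view. For every fixed $s$ with $|s|\le s_\ell$,*
$$(\mathcal V,q)\approx_{\varepsilon_\ell}(\mathcal V,q+sv),\qquad\text{where }\varepsilon_\ell=O(2^\ell d\tau).$$

*Proof.* We use induction on $\ell$.

*Base case.* Use the application of Corollary 4.2 that defines $F_0$. Take $\zeta=v$ and $h=s\hat v$, or $h=0$ in the event $F_0=\mathbb R^R$, which has probability at most $\tau$. Let $\mathcal J$ contain the attack coins, the coefficients of all positive levels, and the noise vectors of the first $R-1$ masks of level $0$.

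The view is a function of $\mathcal W$, so shifting $q$ by $s\hat v$ costs $O(\tau)$. Since $\|s(v-\hat v)\|\le\tau\nu$, replacing $\hat v$ by $v$ costs another $\tau$ by (P1).

*Inductive step.* Let $q$ be the $t$-th vector of a level-$\ell$ batch $\mathcal B$ spawned by a block $U$. Write $K=K_\ell$, and let $(\alpha_j,\gamma_j,g_j)$ be the coefficients of the $j$-th vector of $\mathcal B$.

**Step 1: Perturb the block.** Let $q^*$ be the last column of $U$, and let $\mathcal V^*$ be its view. This view contains the state at the start of the parent batch, all earlier vectors of that batch, and $\omega_{\ell-1}$. It therefore determines $\sigma_{\mathcal B}$, the first $R-1$ columns of $U$, the key $K$ and all level-$\ell$ coefficients.

Thus $(\mathcal V,q)$ is a function of $(\mathcal V^*,q^*)$. Let $(\mathcal V',q')$ be the same function of $(\mathcal V^*,q^*+s_{\ell-1}v)$. In other words, we regenerate $\mathcal B$ from
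$$U'=U+s_{\ell-1}\,v\,e_R^\top,$$
keeping $\sigma_{\mathcal B}$ and $v$ unchanged. By induction, $(\mathcal V,q)\approx_{\varepsilon_{\ell-1}}(\mathcal V',q')$. It suffices to prove
$$(\mathcal V',q')\approx_{O(d\tau)}(\mathcal V',q'+sv),\tag{6}$$
since then $\varepsilon_\ell\le2\varepsilon_{\ell-1}+O(d\tau)$.

**Step 2: Find a combination of columns that $K$ still masks.** Let $G$ be an independent uniformly random $R\times R$ orthogonal matrix, and put $\widetilde U=UG^\top$.

The state $\sigma_{\mathcal B}$ does not depend on the coefficients of the columns of $U$. Given all other randomness of the game, these columns are independent, identically distributed, centered Gaussian vectors. So the conditional law of $U$ is invariant under right multiplication by orthogonal matrices. It follows that $G$ is independent of $(\widetilde U,\sigma_{\mathcal B},\omega_{\ell-1})$.

Apply Corollary 4.2 with $\sigma=\sigma_{\mathcal B}$, with $\mathcal U$ the column space of $\widetilde U$, and with
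$$\mathcal I=(\widetilde U,\omega_\ell,\alpha_1,\dots,\alpha_{t-1}).$$
This is permitted because $K$ is independent of $\mathcal I$ and $t\le bR\le D/2$. The resulting subspace $F$ is independent of $G$, jointly with $\widetilde U$.

When $\dim F<R$, choose a unit vector $\widetilde w\perp\widetilde U^\top F$ as a function of $(\widetilde U,F)$. Otherwise take $\widetilde w=e_1$. Then $w=G^\top\widetilde w$ is a uniform unit vector, and $Uw=\widetilde U\widetilde w$.

By (P3), Lemma 3.2 and Markov's inequality, except with probability $O(d\tau)$ we have
$$Uw\perp F,\qquad|w_R|\ge\tau,\qquad\|U\|\le1/\tau.$$
On this event set $\theta=\frac{s}{s_{\ell-1}w_R}\,w$. Otherwise set $\theta=0$. Let $h=U\theta$. Since $s_\ell/s_{\ell-1}=\tau^3$, we always have
$$\|\theta\|\le\tau^2,\qquad\|h\|\le\tau,\qquad h\in\mathcal U\cap F^\perp.$$
Except with probability $O(d\tau)$, we also have $U'\theta=h+sv$.

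**Step 3: Shift the coefficients.** The vector $\gamma_t\sim\mathcal N(0,I_R/R)$ is independent of $\theta$, of $\mathcal V'$, and of everything else used to form $q'$. By (P1), replacing $\gamma_t$ by $\gamma_t+\theta$ costs at most $\sqrt R\,\tau^2$. This replacement adds $U'\theta$ to $q'$. Hence
$$(\mathcal V',q')\approx_{O(d\tau)}(\mathcal V',q'+h+sv).$$

**Step 4: Absorb $h$.** In Corollary 4.2 take
$$\zeta=v,\qquad\mathcal J=(G,\gamma_1,\dots,\gamma_t,g_1,\dots,g_{t-1}),\qquad(\alpha,g)=(\alpha_t,g_t).$$
The variable $\mathcal J$ is independent of $(\mathcal I,K,\sigma_{\mathcal B})$. Neither $v$ nor $h$ depends on $(\alpha_t,g_t)$, so the hypotheses hold.

The tuple $\mathcal W$ determines $U=\widetilde UG$, and hence $U'$, $\mathcal V'$ and $U'\gamma_t$. Therefore $(\mathcal V',q'+sv)$ is a function of $(\mathcal W,K\alpha_t+\nu g_t)$. The same function applied to $(\mathcal W,K\alpha_t+\nu g_t+h)$ gives $(\mathcal V',q'+h+sv)$. By the corollary, these two pairs are $O(\tau)$-close. Together with Step 3, this proves (6). ∎

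Since $2^L\le d$, we obtain $\varepsilon_L=O(d^{-8})$.

## 6 Analysis of the Attack

Let $T$ be the number of rounds played. Let $u_0$ and $u_{\rm end}$ be the first and last values of $u$. We show that the game ends early, and that it rarely ends by collapse.

**Lemma 6.1.** $\Pr[T=Q]\le0.01$.

*Proof.* Consider a round that is played, and condition on the past and on $q_t$. The bit $o_t$ is then a function of $y_t$. Let $\phi(y)$ be the probability that $o_t=1$ when $y_t=y+z_t$. The conditional probability of catching the data structure in this round is
$$p_t=\tfrac14\phi(0)+\tfrac14(1-\phi(u)).$$
By (P4), in a step round
$$\mathbb E[o_t\langle z_t,u\rangle]=\int_0^1\langle\nabla\phi(\lambda u),u\rangle\,d\lambda=\phi(u)-\phi(0)=1-4p_t.$$
The expected change in $\|u\|^2$ during the round is therefore at most
$$\frac12\Big(-\frac{2(1-4p_t)}R+\frac{\mathbb E\|z_t\|^2}{R^2}\Big)=-\frac1{2R}+\frac{4p_t}R.$$

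Sum over the rounds played. The expected sum of the $p_t$ is the probability of being caught, which is at most $1$. Since $\|u_{\rm end}\|^2\ge0$,
$$\mathbb E\,T\le2R\|u_0\|^2+8=800\kappa^2R^2+8.$$
Markov's inequality completes the proof. ∎

**Lemma 6.2.** *The vector $u$ collapses with probability at most $0.04$.*

*Proof.* Let $c_t$ indicate that round $t$ is played, is a step round, and has $o_t=1$. Put $\beta_t=\langle z_t,v\rangle$ and $Y=\sum_{t\le Q}c_t\beta_t$. Then $\langle u_0-u_{\rm end},v\rangle=Y/R$. We bound $\mathbb E\,Y^2$.

Let $W_t$ consist of the game state before round $t$, the vector $v$, the index $i$ and the coins of earlier rounds. It is a function of the view of $q_t$. The coins of round $t$ are independent of $(W_t,q_t)$.

Let $H_t$ consist of $W_t$, the type of round $t$, the number $\lambda_t$ and the vector $z_t-\beta_tv$. Then $\beta_t\sim\mathcal N(0,1)$ is independent of $(H_t,q_t)$. Moreover,
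$$c_t=\chi_t(H_t,\ q_t+\delta\beta_tv)$$
for a fixed $\{0,1\}$-valued function $\chi_t$.

We have $|\delta\beta_t|\le s_L$ except with probability at most $\tau^2$. Conditioning on $\beta_t$ and applying Lemma 5.1 gives
$$(H_t,\beta_t,q_t+\delta\beta_tv)\approx_{O(d^{-8})}(H_t,\beta_t,q_t).$$

For $j<t$, the product $c_j\beta_j$ is a function of $W_t$. By independence,
$$\mathbb E\big[c_j\beta_j\cdot\beta_t\,\chi_t(H_t,q_t)\big]=0.$$
Under either distribution, the second moment of this expression is at most $\mathbb E[\beta_j^2\beta_t^2]=1$. So (P5) gives $|\mathbb E[c_j\beta_jc_t\beta_t]|=O(d^{-4})$. Consequently
$$\mathbb E\,Y^2\le Q+O(Q^2d^{-4})\le2Q.$$

By (5), $\langle u_0,v\rangle\ge14\kappa\sqrt R$ with probability at least $0.97$. On that event, collapse requires $Y/R\ge8\kappa\sqrt R$. By Markov's inequality applied to $Y^2$, this has probability at most $2Q/(64\kappa^2R^3)=O(1/R)\le0.01$. ∎

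**Proof of Theorem 3.1.** By Lemmas 6.1 and 6.2, the data structure is caught with probability at least $0.95$. By Lemma 3.2, it answers incorrectly with probability at least $0.94$. ∎

**Proof of Theorem 1.1.** For part 1, take
$$L=\lceil2/\mu\rceil,\qquad R=\big\lfloor\min\{\sqrt Q/(400\kappa),\ d^{1-\mu}\}\big\rfloor.$$
The attack uses $\lceil10^5\kappa^2R^2\rceil\le Q$ queries. We have $D=\Omega(d)$, $R=o(D/\log d)$ and $b^L=\Omega(d^2)$, so (1) holds for large $d$ and $Q$. Pad the matrix with zero rows. Theorem 3.1 shows that a robust data structure needs more than $RD/2000$ bits.

For part 2, take
$$L=\lfloor\log_2d\rfloor,\qquad R=\big\lfloor\min\{\sqrt Q/(400\kappa),\ cd/\log^3d\}\big\rfloor$$
for a small constant $c$. Now $D=\Theta(d/\log d)$ and $b\ge4$, so $b^L\ge d^2/4$ and (1) holds again. The entries have $O(L\log d)=O(\log^2d)$ bits.

For $\kappa>1$, the matching upper bounds are those described in Section 1.1. ∎

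## 7 Applications

### 7.1 Application: Turnstile Streams

**Proof of Theorem 1.2.** For the upper bound, maintain $x$ and $SA$. Here $S$ consists of $O(\log N)$ independent constant-size AMS sketches with four-wise independent signs [AMS99]. This is a linear sketch of $(A,x)$ using $O(d\log^2N)$ bits. On an oblivious stream, the median of the estimates obtained from $(SA)x$ is correct at all times with high probability.

For the lower bound, we turn a robust streaming algorithm into a data structure with the same memory. To preprocess, insert the entries of $A$. To answer a query, insert the entries of $x$, record the output, and delete them again. With $Q=d^2$ queries, the stream has $O(d^3)=O(N^{3/2})$ updates. Part 1 of Theorem 1.1 gives a lower bound of $\Omega(d^{2-\mu})$, which is $\Omega(N^{1-\mu})$. ∎

### 7.2 Application: Least-Squares Regression

Here the data structure preprocesses a design matrix $B$ with $d$ rows and at most $d$ columns. Each query is a label vector $x$. The answer must approximate $\min_w\|Bw-x\|_2$ within a constant factor.

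**Theorem 7.1.** *Both lower bounds of Theorem 1.1 hold for least-squares cost queries.*

*Proof.* We first show that the hard matrix is well conditioned. With $S=A_{\ell-1}A_{\ell-1}^\top$, we have
$$A_\ell A_\ell^\top=S^{1/2}(I+G_\ell G_\ell^\top)S^{1/2},\qquad G_\ell=S^{-1/2}A_{\ell-1}K_\ell.$$
Given the earlier keys, $G_\ell$ is a standard Gaussian $R\times D$ matrix.

By (1), $400RL^2\le D$. Hence (P2) shows that, with probability $1-o(1)$, all singular values of all the $G_\ell$ lie in $\sqrt D\,(1\pm\frac1{10L})$. Multiplying over the levels, the ratio of the extreme singular values of $A$ is at most $2$. Since $AA^\top\succeq I$, and clipping occurs with probability $o(1)$, the ratio is at most $3$ after rounding, with probability $1-o(1)$.

The integer matrix sent by the adversary has the form $A^\circ=[\nu^{-1}I_R\mid X]$. The columns of
$$B=\begin{pmatrix}-X\\ \nu^{-1}I_{d-R}\end{pmatrix}$$
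span its kernel. Therefore
$$\sigma_{\min}(A^\circ)\min_w\|Bw-x\|\ \le\ \|A^\circ x\|\ \le\ \sigma_{\max}(A^\circ)\min_w\|Bw-x\|.$$

Store the exponent of a power of two in $[\sigma_{\max}(A^\circ),2\sigma_{\max}(A^\circ)]$, and multiply each regression answer by this power. This turns a $\kappa$-approximate regression data structure into a $6\kappa$-approximate norm data structure for these matrices, using $O(\log d)$ additional bits. Theorem 3.1 now applies with the parameter choices used for Theorem 1.1. ∎

Thus, for $d^2$ adaptive label vectors, no data structure improves on storing the design matrix by more than polylogarithmic factors.

### 7.3 Application: $\ell_p$ Norm Queries

The matrix-vector application in [CSWZZZ23] covers all $p\in(0,2]$. Our lower bound covers the same range.

**Theorem 7.2.** *For each fixed $p\in(0,2]$, both lower bounds of Theorem 1.1 hold for estimating $\|Ax\|_p$.*

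*Proof.* There is an absolute constant $C'$ such that, for every $R$, some matrix $G\in\{\pm1\}^{C'R\times R}$ satisfies
$$\|Gy\|_2\le C'\sqrt R\,\|y\|_2\qquad\text{and}\qquad\|Gy\|_1\ge R\|y\|_2/C'$$
for all $y$ [LPRTV05]. Hölder's inequality then gives $\|Gy\|_p=\Theta_p(R^{1/p}\|y\|_2)$.

Fix such a $G$. An $\ell_p$ data structure for $GA^\circ$, which has at most $d$ rows, yields a constant-factor $\ell_2$ data structure for $A^\circ$ with the same memory. Apply Theorem 3.1 as before. ∎
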